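\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}\newcommand{\J}{\mathcal J}\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Mixing without well-posedness]{Mixing without well-posedness for dissipative PDEs with bounded degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a class of parabolic systems, including the three-dimensional Navier--Stokes equations, mixes in total variation under a bounded random force exciting a fixed finite set of Fourier modes. Solutions need not be unique, and the force need not be Markovian or have independent coordinates. If its restrictions to unit time intervals are i.i.d., the mixing is exponential.
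\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper concerns randomly forced parabolic systems with a quadratic nonlinearity,
\begin{equation}\label{eq}
\partial_tu+\nu Au+B(u,u)=\eta(t),\qquad u(t)\in H.
\end{equation}
Here $H$ is a space of zero-mean vector fields on the torus $\T^d$, $A=-\Delta$ and $\nu>0$. The main example is the Navier--Stokes system with $d=2$ or $3$. We ask whether the law $\D(u(t))$ forgets the initial state as $t\to\infty$; see \cite{KS} for background. The known answers fall into three groups.

\smallskip
a) \emph{White noise, $d=2$.} Hairer and Mattingly \cite{HM} proved unique ergodicity for every $\nu$ with a noise in four modes.

b) \emph{Bounded noise.} Kuksin, Nersesyan and Shirikyan \cite{KNS} proved exponential mixing for degenerate random Haar series. Kuksin and Zhang \cite{KZ} gave a shorter proof for non-degenerate ones, which covers well posed quasilinear parabolic systems. Forces with memory are treated in \cite{KS2,GK}. All these works need a well posed equation. For PDEs they give convergence in the Lipschitz-dual distance, and total variation is reached in \cite{GK} only for finite-dimensional systems.

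c) \emph{White noise, $d=3$.} Markov families of weak solutions are known to be ergodic if the noise excites all modes \cite{DD,FR,Od}, or all but finitely many \cite{RX,ADX}. The case of few modes is treated in \cite{Ro} for Galerkin truncations.
\smallskip

The two restrictions in b) have a common cause. The couplings used there bring two solutions together asymptotically, but never make them equal. If solutions can become singular and then be continued in several ways (cf.\ \cite{ABC}), closeness may be lost at the first singularity. We shall make two solutions \emph{equal in finite time}, using only a few modes.

Let $H_0$ be spanned by the modes with wave vectors $\pm e_1,\dots,\pm e_d,\pm(e_1+e_2)$. For the Navier--Stokes system its dimension is $6$ if $d=2$ and $16$ if $d=3$. Our assumptions on the force, made precise in Section \ref{s_set}, are the following:

\smallskip{\it
(H1) it is bounded in a space of functions analytic in $x$;

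(H2) given the past, it is small on the next unit time interval with positive probability;

(H3) given the past, its law changes little in total variation if we add a small bump with values in $H_0$, with constants polynomial in the inverse duration of the bump.}
\smallskip

They hold for the Haar series of \cite{KNS,KZ} if the coefficients decay exponentially in the wave vector and at most geometrically in the Haar level. The force may take all its values in $H_0$. On each unit time interval let us select, in any measurable way, a Leray solution of the Navier--Stokes system. We prove in Theorem \ref{t_NS} the following result:

\medskip\noindent
{\it Let $d=2$ or $3$ and $\nu>0$. Under (H1)--(H3) any two selected solutions satisfy $\|\D u(n)-\D u'(n)\|_{var}\to0$. If the restrictions of $\eta$ to unit intervals are i.i.d.\ and the selection does not depend on time, there is a unique stationary measure $\mu$, and for all $u(0)\in H$
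\[
\|\D u(n)-\mu\|_{var}\le C(1+\|u(0)\|)\kappa^n,
\]
where $C$ and $\kappa<1$ do not depend on the selection.}
\medskip

If the solution starting from rest is a.s.\ regular, then no selection is needed: \emph{all} adapted Leray solutions have the same asymptotic law (Corollary \ref{c_all}). We know of no published mixing theorem for the three-dimensional system with a degenerate bounded force. The convergence in total variation, and the absence of any independence or mixing assumption on $\eta$ in the first assertion, go beyond \cite{KNS,KZ,KS2,GK} already for $d=2$.

The proof rests on a comparison of two exponents. Viscosity damps the frequency $K$ by $e^{-\nu K^2t}$. We show that, along a slightly randomised trajectory, the frequencies below $K$ can be controlled at a cost of about $\exp(K^{5/3})$. Since $5/3<2$, an iteration on shrinking time intervals converges, as in the method of Lebeau and Robbiano \cite{LR}. Each step uses the regularised inverse and the change of variables of \cite{KNS,KZ}. High frequencies are reached by the brackets of \cite{AS,Ro,Sh}. The main new point is Lemma \ref{l_comm}, which realises these brackets at the required cost in the presence of an arbitrary bounded force. We also borrow the norm of \cite{LL}, the Dirichlet quotient of \cite{BT}, and a determinant count familiar from linear bandit problems \cite{DHK}.

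Some questions remain open. Kick forces and compound Poisson forces violate (H3) and are not covered. Because of (H1), our theorem does not contain that of \cite{KZ}. We do not know whether, for $d=3$, the measure $\mu$ can depend on the selection.

\medskip\noindent
{\it Notation.} Constants $C,c>0$ may depend on the equation and on the constants in our assumptions. We write $\D(\xi)$ for the law of $\xi$, and $\|\mu-\mu'\|_{var}=\sup_\Gamma|\mu(\Gamma)-\mu'(\Gamma)|$. The norm and scalar product of $L^2$, with normalised measure, are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The latter is extended bilinearly to complex vectors. A dyadic interval is one of the form $[l2^{-j},(l+1)2^{-j})\subset[0,1)$.

\section{Mixing for a class of parabolic systems}

\subsection{Settings and assumptions}\label{s_set}

Let $d\ge2$ and $\T^d=\R^d/2\pi\Z^d$. For $k\in\Z^d\setminus\{0\}$ let $E_k$ be a subspace of $\mathbb C^{d'}e^{ik\cdot x}$, with $\overline{E_k}=E_{-k}$. Let $H$ consist of the real elements of the $L^2$-closure of $\bigoplus E_k$. Let $\Pi$ be the orthogonal projection onto $H$, and $\Pi_N$ that onto the space $H_N$ of modes $|k|\le N$. We take
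\[
B(u,v)=\Pi\sum_j\partial_j\beta_j(u,v),\qquad Q(u,v)=B(u,v)+B(v,u),
\]
where the $\beta_j$ are bilinear maps on $\R^{d'}$. After rescaling $u$ we may assume that
\begin{equation}\label{Bk}
|\widehat{B(u,v)}_k|\le|k|\sum_l|\hat u_l||\hat v_{k-l}|.
\end{equation}
Let $\{\phi_i\}$ be an orthonormal basis of the space $H_0$ of the Introduction. Fix $0<\sigma\le\nu/8$ and put
\[
|u|_s=\sum_k|k|^{-1}e^{s|k|}|\hat u_k|,\qquad [\eta]_J=\int_J|\eta(t)|_\sigma\,dt,\qquad[\eta]=[\eta]_{[0,1]}.
\]
Note that $\|u\|\le\|u\|_{L^\infty}\le C|u|_\sigma$. We call a pair $(v,\eta)$ \emph{tame} on $J=[t_0,t_1]\subset[0,1]$ if $|v|_\sigma+[\eta]_J\le\nu/4$.

\begin{lem}\label{l_tame}
For a tame pair, \eqref{eq} has a unique bounded solution $u$ on $J$ with $u(t_0)=v$. This solution and its Galerkin approximations $u^N\in H_N$ satisfy
\[
|u(t)|_\sigma,\ |u^N(t)|_\sigma\le|v|_\sigma+[\eta]_{[t_0,t]},\qquad\|u(t)-u^N(t)\|\le Ce^{-\sigma N/2}.
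\]
\end{lem}

\begin{proof}
Let $s(t)\in[0,\sigma]$ be Lipschitz with $0\le s'\le\nu/4$. Here $s\equiv\sigma$ suffices; the general case is for later use. Put $y=|u^N|_{s(t)}$ and $Y=\sum|k|e^{s(t)|k|}|\hat u^N_k|$. Since $(\sum e^{s|k|}|\hat u_k^N|)^2\le yY$, inequality \eqref{Bk} gives $y'\le(y-3\nu/4)Y+|\eta|_\sigma$. So if $y(t_0)+[\eta]_J\le\nu/4$, then
\begin{equation}\label{yY}
y(t)+\frac\nu4\int_{t_0}^tY\le y(t_0)+[\eta]_{[t_0,t]}.
\end{equation}
A subsequence of the $u^N$ converges to a solution $u$ with the same bound. For bounded $u_1,u_2$ we have $|\langle B(u_1,u_1)-B(u_2,u_2),w\rangle|\le C\|u_1-u_2\|\|\nabla w\|$. With $w=u_1-u_2$ this gives uniqueness. With $w=\Pi_Nu-u^N$ and Gronwall's lemma it gives $\|w\|\le C\sup_t\|u-\Pi_Nu\|\le Ce^{-\sigma N/2}$.
\end{proof}

Let $\eta(t)$, $t\in\R$, be a random force and $\eta_j=\eta(j-1+\cdot)|_{[0,1]}\in L^2(0,1;H)$. Let $(\F_j)_{j\in\Z}$ be a filtration such that $\eta_j$ is $\F_j$-measurable. We study the system
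\begin{equation}\label{RDS}
u_j=S_j(u_{j-1},\eta_j),\qquad j\ge1,
\end{equation}
where the maps $S_j:H\times L^2(0,1;H)\to H$ are merely Borel. We assume the following about the equation and these maps, with constants independent of $j$.

\begin{itemize}
\item[(A1)] (\textbf{Splitting}). {\it If $k,l$ are not parallel and $|k|\ne|l|$, then each unit vector of $E_{k+l}$ is a linear combination of vectors $Q(X,Y)$ with unit $X\in E_k$, $Y\in E_l$, and the moduli of the coefficients sum to at most $C(|k|+|l|)^C$.}
\item[(A2)] (\textbf{Dissipativity}). {\it $\|S_j(v,\eta)\|\le\gamma\|v\|+C[\eta]$, where $\gamma<1$.}
\item[(A3)] (\textbf{Regularity near zero}). {\it If $(v,\eta)$ is tame on $[0,1]$, then $S_j(v,\eta)=u(1)$ with $u$ as in Lemma \ref{l_tame}. If $\|v\|+[\eta]\le c$, then $|S_j(v,\eta)|_\sigma\le C(\|v\|+[\eta])$.}
\end{itemize}

Let $\ell_j$ be the regular conditional law of $\eta(j+\cdot)\in L^2_{loc}(\R_+;H)$ given $\F_j$. For a function $\chi$ and a dyadic interval $I$ put $\chi_I(t)=\chi((t-\inf I)/|I|)$. We assume that the following hold a.s., for all $j$.

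\begin{itemize}
\item[(H1)] (\textbf{Boundedness}). {\it $|\eta(t)|_\sigma\le R$ for all $t$.}
\item[(H2)] (\textbf{Recurrence to zero}). {\it $\PP([\eta_{j+1}]\le\eps\mid\F_j)\ge c(\eps)>0$ for every $\eps>0$.}
\item[(H3)] (\textbf{Almost invariance}). {\it There are $a\in(0,1]$, $q\ge0$ and a bounded function $\chi$, vanishing outside $[0,1)$, with $\int\chi=1$, such that
\[
\|\ell_j(\,\cdot+s\chi_I\phi_i)-\ell_j\|_{var}\le C|s|^a|I|^{-q}
\]
for all $|s|\le1$, all $i$ and all dyadic $I$.}
\end{itemize}

By (A2) and (H1) there is $R_*$ such that $\|u_j\|\le\gamma^j\|u_0\|+R_*-1$, and every ball $\{\|u\|\le R_0\}$ with $R_0\ge R_*$ is invariant for \eqref{RDS}.

\subsection{Main results}

\begin{thm}\label{t_main}
Assume (A1)--(A3) and (H1)--(H3), and let $R_0\ge R_*$. There is a sequence $\eps_n\to0$ such that any two trajectories of \eqref{RDS} with $\F_0$-measurable initial data of norm at most $R_0$ satisfy
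\[
\|\D(u_n,\eta(n+\cdot))-\D(u_n',\eta(n+\cdot))\|_{var}\le\eps_n.
\]
The sequence depends on the maps $S_j$ only through the constants in (A2), (A3).
\end{thm}

The pair $(u_n,\eta(n+\cdot))$ determines the trajectory after time $n$, so the estimate holds for the laws of the whole future trajectories.

\begin{thm}\label{t_final}
Assume in addition that $S_j=S$ does not depend on $j$.

(i) If the sequence $(\eta_j)$ is stationary, there is a measure $\mu$ such that $\|\D u_n-\mu\|_{var}\to0$ for all bounded $\F_0$-measurable initial data.

(ii) If the $\eta_j$ are i.i.d., then $\mu$ is the only stationary measure of the Markov chain \eqref{RDS}, and its transition function satisfies
\[
\|P_n(u,\cdot)-\mu\|_{var}\le C(1+\|u\|)\kappa^n,\qquad u\in H,
\]
with some $\kappa<1$.
\end{thm}

\begin{proof}
(i) Let $\mu_n$ be the law of $u_n$ for $u_0=0$. By stationarity, $\mu_{n+m}$ is the law at time $n$ of the trajectory starting from $0$ at time $-m$. At time $0$ that trajectory is $\F_0$-measurable and has norm at most $R_*$. Hence $\|\mu_{n+m}-\mu_n\|_{var}\le\eps_n$, and $\mu_n$ has a limit $\mu$. Theorem \ref{t_main} extends the convergence to other initial data.

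(ii) Take $R_0=R_*$ and $n_0$ with $\eps_{n_0}\le1/2$. Then $P_{n_0}$ is a $1/2$-contraction, in total variation, on the probability measures on the ball of radius $R_*$. This gives exponential convergence to $\mu$ on that ball, with a rate $\kappa$ that we may take larger than $\gamma$. It also shows that $\mu$ is stationary. A trajectory from $u$ is in the ball as soon as $\gamma^j\|u\|\le1$, which yields the estimate. Uniqueness follows by dominated convergence.
\end{proof}

\subsection{Main lemma and proof of Theorem \ref{t_main}}

We shall add to $\eta$ an auxiliary noise so small that, by (H3), the law of the force hardly changes. Let $r=(q+2)/a\ge2$. For large $M$ let $\delta(M)$ be the largest power of two not exceeding $e^{-(\log M)^3}$. Put
\begin{equation}\label{U}
U=\sum_{|I|\le\delta(M)}\ \sum_i|I|^r\xi_{Ii}\,\chi_I\phi_i .
\end{equation}
The intervals $I$ are dyadic, and the $\xi_{Ii}$ are i.i.d.\ with a fixed smooth density supported in $[-1,1]$. Whenever all $|\xi_{Ii}|\le2$, we have $\sup_t|U(t)|_\sigma\le C\delta(M)\le\nu/16$. Below, $S$ stands for any of the maps $S_j$; they agree on tame pairs.

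\begin{lem}[Main lemma]\label{l_main}
Let $M$ be large. Let $\eta$ be a non-random force with $|\eta(t)|_\sigma\le R$ and $[\eta]\le\nu/16$. If
\begin{equation}\label{vv}
|v|_\sigma,\ |v'|_\sigma\le\nu/16,\qquad\|v-v'\|\le e^{-M},
\end{equation}
then $\|\D S(v,\eta+U)-\D S(v',\eta+U)\|_{var}\le Ce^{-M/5}$.
\end{lem}

The proof occupies Sections \ref{s_br} and \ref{s_pf}. For a force $\zeta$ on $\R_+$ put $\zeta^+=\zeta(1+\cdot)$ and $b(\zeta)=(1-16[\zeta]/\nu)_+$.

\begin{lem}\label{l_loc}
Almost surely, for all $v,v'$ satisfying \eqref{vv} and all Borel $\Theta$ with $0\le\Theta\le1$,
\[
\Big|\int b(\zeta)\big(\Theta(S(v,\zeta),\zeta^+)-\Theta(S(v',\zeta),\zeta^+)\big)\,\ell_j(d\zeta)\Big|\le\omega(M):=C\big(\delta(M)+e^{-M/5}\big).
\]
\end{lem}

\begin{proof}
By (H3), translation by a partial sum of \eqref{U} changes $\ell_j$ by at most $C\sum_{|I|\le\delta(M)}|I|^2\le C\delta(M)$. Total variation is lower semicontinuous under weak convergence, so the same is true for translation by $U$. Hence, with an error $C\delta(M)$, we may replace $\zeta$ by $\zeta+U$ in the integrand and average over $U$. This leaves $\zeta^+$ unchanged, and $|b(\zeta+U)-b(\zeta)|\le C\delta(M)$. It remains to apply Lemma \ref{l_main} for each $\zeta$ with $b(\zeta)>0$.
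\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
Fix $M$. By (A2) and (A3) there are $L$ and $\eps$, depending on $M$ and $R_0$, with the following property: if $[\eta_{j-L+1}],\dots,[\eta_j]\le\eps$, then $u_j,u_j'$ satisfy \eqref{vv}. For $j\ge L$ let $a_j$ be the indicator of this event, and put
\[
b_j=b(\eta(j+\cdot)),\qquad \pi_j=\prod_{L\le i<j}(1-a_ib_i),\qquad w_j=a_j\pi_j .
\]
Then $w_j$ is $\F_j$-measurable, and
\begin{equation}\label{part}
1=\sum_{L\le j<n}w_jb_j+\pi_n .
\end{equation}
By (H2), $\E(b_j\mid\F_j)\ge c_0:=c(\nu/32)/2$, and $c_0$ does not depend on $M$. So \eqref{part} gives $\sum_j\E w_j\le1/c_0$. Applying (H2) to consecutive groups of $L+1$ time steps, we also get
\[
\E\pi_n\le\big(1-c_0c(\eps)^L\big)^{\lfloor n/(L+1)\rfloor}.
\]

Let $0\le\Theta\le1$ be Borel. For $j<n$ the value $\Theta(u_n,\eta(n+\cdot))$ is a Borel function of $(u_{j+1},\eta(j+1+\cdot))$, and this function is the same for both trajectories. Multiply $\Theta(u_n,\eta(n+\cdot))-\Theta(u_n',\eta(n+\cdot))$ by \eqref{part}, and condition the $j$-th term on $\F_j$. By Lemma \ref{l_loc}, the distance in the theorem is at most $\omega(M)/c_0+\E\pi_n$. Let $n\to\infty$, and then $M\to\infty$.
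\end{proof}

\subsection{A bracket estimate}\label{s_br}

In this subsection and the next, $M$ is large and
\[
K=M^{4/7},\qquad N=K^2,\qquad\delta=\delta(M),\qquad\Lambda=N^{C_0}.
\]
The constant $C_0$ is fixed so large that $\Lambda$ dominates all the polynomial bounds below. Put $F(u)=-\nu Au-\Pi_NB(u,u)$, and write $Q$ for $\Pi_NQ$.

Let $\X_0=\{\phi_i\}$. Let $\X_{n+1}$ consist of the complex vectors of norm at most $1$ which are linear combinations of elements of $\X_n$ and of vectors $Q(X,Y)$ with $X,Y\in\X_n$, the moduli of the coefficients summing to at most $\Lambda$.

\begin{lem}\label{l_gen}
There is $n_*\le\log_2K+C$ such that $\X_{n_*}$ contains the unit vectors of all $E_k$ with $|k|\le K+1$.
\end{lem}

\begin{proof}
Say that $k$ is reached at step $n$ if $\X_n$ contains the unit vectors of $E_k$. The wave vectors of $H_0$ are reached at step $1$. Any $k$ with $|k|>1$ is joined to $e_1+e_2$ by a lattice path which avoids $\{|k|\le1\}$ and has no edge on a coordinate axis. Assumption (A1) applies along each edge. So all $|k|\le4\sqrt d+1$ are reached at a step $n_0$ independent of $M$.

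Given $m\ne0$, consider the $3^d$ lattice points of the cube centred at a lattice point nearest to $m/2$. At most $3$ of them are parallel to $m$, and at most $3^{d-1}$ satisfy $|k|=|m-k|$. Choose any other point $k$, and put $l=m-k$. Then (A1) applies to $k,l$, and $|k|,|l|\le|m|/2+2\sqrt d$. By induction, all $|m|\le4\sqrt d+2^s$ are reached at step $n_0+s$, for $s\le\lceil\log_2K\rceil$.
\end{proof}

Consider the Galerkin system together with its adjoint linearisation,
\begin{equation}\label{lift}
\dot u=F(u)+\Pi_N\eta(t),\qquad\dot p=-DF(u)^*p .
\end{equation}
Here $\eta$ is any force with $\|\eta(t)\|\le C$. The system is polynomial, and we let $z=(u,p)$ be complex. Let $R_1$ be a constant bounding $\|z\|$ when $|u|_\sigma\le\nu/4$ and $\|p\|\le2$, and put $\mathfrak B_s=\{\|z\|<R_1+1+s\}$.

For an operator $\mathcal T$ on holomorphic functions, let $\nn{\mathcal T}_\rho$ be the least constant such that
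\[
\sup_{\mathfrak B_s}|\mathcal Tf|\le\nn{\mathcal T}_\rho\sup_{\mathfrak B_{s+\rho}}|f|,\qquad0\le s\le1-\rho .
\]
This norm does not increase with $\rho$, and $\nn{\mathcal T\mathcal T'}_{\rho+\rho'}\le\nn{\mathcal T}_\rho\nn{\mathcal T'}_{\rho'}$. We use the values $\rho_n=5^{n-n_*-1}$. Note that $\rho_0\ge N^{-C}$.

Let $\partial_X$ be the derivative in the direction $(X,0)$, which we also denote by $X$. Let $\Phi_I$ be the flow of \eqref{lift} over an interval $I$, and $T_If=f\circ\Phi_I$. Let $\beta$ be a finite set of pairs $(I',i)$ with disjoint dyadic $I'\subset I$. Add the force $\sum_{(I',i)\in\beta}|I'|^rx_{I'i}\chi_{I'}\phi_i$ to $\eta$, and differentiate $T_I$ once in each $x_{I'i}$ at $x=0$. We denote the result by $T_I^\beta$; in particular $T_I^\emptyset=T_I$. If $I_2$ immediately follows $I_1$, then
\begin{equation}\label{prod}
T_{I_1}^{\beta_1}T_{I_2}^{\beta_2}=T_{I_1\cup I_2}^{\beta_1\cup\beta_2}.
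\end{equation}

On $\mathfrak B_2$ the vector field \eqref{lift} and its derivatives are bounded by $N^C$, and its $p$-component is affine in $u$. So for $|I|\le1/\Lambda$ and $\|X\|,\|Y\|\le1$ we have, on $\mathfrak B_1$,
\begin{gather*}
\Phi_I=\mathrm{id}+O(N^C|I|),\qquad D\Phi_I=1+O(N^C|I|),\\
D^2\Phi_I(X,Y)=-|I|\,Q(X,Y)+O(N^C|I|^2).
\end{gather*}
The chain rule gives
\begin{align*}
[\partial_Y,T_I]f&=Df(\Phi_I)(D\Phi_IY-Y),\\
[\partial_X,[\partial_Y,T_I]]f&=Df(\Phi_I)\,D^2\Phi_I(X,Y)+D^2f(\Phi_I)(D\Phi_IX-X,\,D\Phi_IY-Y).
\end{align*}
Hence, by Cauchy's inequalities, in the norm $\nn\cdot_{\rho_0}$ we have
\begin{equation}\label{elem}
\begin{gathered}
\nn{T_I}\le1,\qquad\nn{\partial_X}\le\Lambda,\qquad\nn{T_I-1}+\nn{[\partial_X,T_I]}\le\Lambda|I|,\\
\nn{[\partial_X,[\partial_Y,T_I]]+|I|\,\partial_{Q(X,Y)}}\le\Lambda|I|^2 .
\end{gathered}
\end{equation}
Since $\int\chi_I=|I|$, Duhamel's formula gives in the same way, for dyadic $I$,
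\begin{equation}\label{leaf}
\nn{\,|I|^{-r-1}T_I^{\{(I,i)\}}-\partial_{\phi_i}}_{\rho_0}\le\Lambda|I| .
\end{equation}
No time regularity of $\eta$ has been used.

Split a dyadic interval $I$ of length $\theta\le\delta$ into consecutive intervals $I_1,\dots,I_5$ with
\[
|I_1|=|I_5|=\theta/4,\qquad|I_2|=|I_4|=\theta^2 .
\]
These four intervals are dyadic, and $|I_3|\ge\theta/4$. Define families of dyadic intervals by
\[
\mathcal S_0(I)=\{I\},\qquad\mathcal S_{n+1}(I)=\mathcal S_n(I)\cup\bigcup_{j\ne3}\mathcal S_n(I_j).
\]
Then $\#\mathcal S_n(I)\le5^n$.

\begin{lem}\label{l_comm}
Let $n\le n_*$ and $X\in\X_n$, and let $I$ be dyadic of length $\theta\le\delta$. There are numbers $c_\beta$, independent of $\eta$ and indexed by sets $\beta$ made of intervals from $\mathcal S_n(I)$, such that $\G=\sum c_\beta T_I^\beta$ satisfies
\[
\nn{\G-\partial_X}_{\rho_n}\le\Lambda^{4n+1}\theta,\qquad\sum|c_\beta|\le\theta^{-w_n},\qquad w_n=(r+60)\,3.1^n .
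\]
\end{lem}

\begin{proof}
Since $\log\Lambda^{n_*}\le C(\log M)^2$, we may assume that
\begin{equation}\label{small}
\Lambda^{4n_*+5}\delta\le1,\qquad\delta\le4^{-20}.
\end{equation}
The case $n=0$ is \eqref{leaf}. Suppose the lemma holds for some $n<n_*$, and put $E=\Lambda^{4n+1}$. Let $X,Y\in\X_n$. Let $\G_1,\G_5$ be the operators for $X$ on $I_1,I_5$, and $\G_2,\G_4$ those for $Y$ on $I_2,I_4$. Write $T_j=T_{I_j}$ and define
\[
\mathcal C=\G_2T_3T_4-T_2T_3\G_4,\qquad\mathcal C'=\G_1\mathcal CT_5-T_1\mathcal C\G_5 .
\]
By \eqref{prod}, $\mathcal C'$ is a linear combination of operators $T_I^\beta$. We estimate each factor in the norm $\nn\cdot_{\rho_n}$. From
\[
\mathcal C-[\partial_Y,T_3]=(\G_2-\partial_Y)T_3T_4+\partial_YT_3(T_4-1)-T_2T_3(\G_4-\partial_Y)-(T_2-1)T_3\partial_Y
\]
and \eqref{elem} we get
\[
\nn{\mathcal C-[\partial_Y,T_3]}_{3\rho_n}\le4\Lambda E\theta^2,\qquad\nn{\mathcal C}_{3\rho_n}\le5\Lambda\theta .
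\]
Likewise,
\[
\mathcal C'-[\partial_X,\mathcal C]=(\G_1-\partial_X)\mathcal CT_5+\partial_X\mathcal C(T_5-1)-T_1\mathcal C(\G_5-\partial_X)-(T_1-1)\mathcal C\partial_X .
\]
This operator has norm at most $20\Lambda^2E\theta^2$ in $\nn\cdot_{5\rho_n}$. The factor $\mathcal C$ is already of order $\theta$, which is why $I_1$ and $I_5$ need not be short. Combining these bounds with \eqref{elem}, and using $5\rho_n=\rho_{n+1}$, we find
\[
\nn{\mathcal C'+|I_3|\,\partial_{Q(X,Y)}}_{\rho_{n+1}}\le29\Lambda^2E\theta^2 .
\]
So $-\mathcal C'/|I_3|$ approximates $\partial_{Q(X,Y)}$ with error at most $116\Lambda^2E\theta$. Taking linear combinations, we treat every element of $\X_{n+1}$ with error at most $116\Lambda^3E\theta\le\Lambda^4E\theta$. The sum of the moduli of the coefficients is at most
\[
\Lambda\cdot16\theta^{-1}(\theta/4)^{-w_n}\theta^{-2w_n}\le\theta^{-3-3.05w_n}\le\theta^{-w_{n+1}} .\qedhere
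\]
\end{proof}

Let $W$ be a dyadic interval of length $\delta$. Split it into consecutive intervals $W^-,W^0,W^+$ with $|W^\pm|=\delta^2$. Let $U_W$ be the sum of the terms of \eqref{U} with $I\subset W$.

\begin{lem}\label{l_ball}
Let $\eta$ be non-random with $\|\eta(t)\|\le C$. Let $(u(t),p(t))$ solve \eqref{lift} on $W$ with the force $\eta+U_W$ and a non-random real initial value $z=(u,p)$ such that
\[
|u|_\sigma\le\nu/4,\qquad\|p\|\le2,\qquad\|\Pi_Kp\|\ge1/2 .
\]
Put $f_i=\delta^{-2}\int\chi_{W^+}(t)\langle p(t),\phi_i\rangle\,dt$. Then $\PP(|f_i|\ge e^{-M/50})\ge1/2$ for some $i$.
\end{lem}

\begin{proof}
There are $m$ with $|m|\le K$ and a unit vector $Z\in E_m$ with $|\langle p,Z\rangle|\ge N^{-C}$. Choose $l=\pm e_j$ not parallel to $m$, with $m\cdot l\le0$. Then (A1) applies to $m-l$ and $l$. By Lemma \ref{l_gen} we obtain $X\in\X_{n_*}$ and $i$ such that
\[
|\langle p,Q(X,\phi_i)\rangle|\ge1/\Lambda .
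\]

Let $x$ be the vector of the variables $\xi_{Ij}$ with $I\in\mathcal S_{n_*}(W^-)$. It has at most $N^C$ components. Fix all the other variables and absorb them into $\eta$. Then $f_i$ is a function of $x$, holomorphic and bounded by $C$ in the polydisc of radius $40$.

We have $f_i=(T_{W^-}T_{W^0}\,\mathcal O)(z)$, where $\mathcal O$ expresses $f_i$ through the state at the left end of $W^+$. Only $T_{W^-}$ depends on $x$. On $\mathfrak B_1$ the function $\mathcal O$ differs from $h=\langle p,\phi_i\rangle$ by at most $\Lambda\delta^2$. Along solutions, $\dot h=\langle p,\nu A\phi_i+Q(u,\phi_i)\rangle$. Therefore
\[
(\partial_XT_{W^0}h)(z)=|W^0|\,\langle p,Q(X,\phi_i)\rangle+O(\Lambda\delta^2).
\]
Let $\G=\sum c_\beta T^\beta_{W^-}$ be the operator of Lemma \ref{l_comm} for $X$. Then
\[
\sum c_\beta\,\partial_x^\beta f_i(0)=(\G\,T_{W^0}\mathcal O)(z)=|W^0|\,\langle p,Q(X,\phi_i)\rangle+O(\Lambda^{4n_*+3}\delta^2).
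\]
By \eqref{small} the modulus of this number is at least $\delta^2$.

Each $\partial_x^\beta$ is of order at most one in every variable. So, by Cauchy's inequality, the supremum of $|f_i|$ on the unit polydisc is at least $\delta^{2+2w_{n_*}}$. Since $3.1<2^{5/3}$, we have $w_{n_*}\le CK^{5/3}=CM^{20/21}$. Lemma \ref{l_cartan} of the Appendix now shows that, with probability at least $1/2$,
\[
|f_i|\ge\exp\big(-CM^{20/21}(\log M)^4\big)\ge e^{-M/50}.
\]
This holds for all values of the fixed variables, and the lemma follows.
\end{proof}

\subsection{Proof of the main lemma}\label{s_pf}

Let $\tau(M)$ be the power of two in $[M^{-1/14},2M^{-1/14})$, and let $J$ be a dyadic interval of that length, with endpoints $t_0<t_1$. Put $D=\dim H_N$, so that $M\le D\le N^C$. The first $20D$ dyadic subintervals $W_1,\dots,W_{20D}$ of $J$ of length $\delta$ will be called \emph{windows}. Put $U_J=\sum_\alpha U_{W_\alpha}$.

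Let $\eta$ be non-random with $|\eta(t)|_\sigma\le R+\nu$. Suppose that $(v,\eta+U_J)$ is tame on $J$ whenever all $|\xi_{Ii}|\le2$. Let $u^N$ be the corresponding Galerkin solution, and let $\J(s,t)$ be the flow of its linearisation. Let $\zeta$ be the vector of the variables $\xi_{W^+_\alpha i}$. Put
\[
\J=\J(t_0,t_1),\qquad\A=\partial u^N(t_1)/\partial\zeta .
\]

\begin{prop}\label{p_obs}
With probability at least $1-e^{-M}$,
\begin{equation}\label{obs}
\|\J^*y\|\le e^{M/24}|\A^*y|+e^{-M/8}\|y\|\qquad\text{for all }y\in H_N .
\end{equation}
\end{prop}

\begin{proof}
The function $p(t)=\J(t,t_1)^*y$ solves $\dot p=\nu Ap+\mathcal Rp$. Since $B$ has divergence form and $u^N$ is bounded, $\|\mathcal Rp\|\le C\|\nabla p\|$. For $y\ne0$ put $\tilde p=p/\|p\|$ and $\lambda=\|\nabla\tilde p\|^2$. Then
\[
\dot\lambda=2\nu\|(A-\lambda)\tilde p\|^2+2\langle(A-\lambda)\tilde p,\mathcal R\tilde p\rangle\ge-C\lambda,\qquad
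\frac d{dt}\log\|p\|\ge\nu\lambda-C\sqrt\lambda .
\]
If $\lambda(t_0)\ge K^2/4$, these inequalities give $\|y\|\ge e^{cK^2\tau(M)}\|\J^*y\|$. As $K^2\tau(M)\ge M^{15/14}$, we get \eqref{obs}. Otherwise $\tilde p(t_0)$ belongs to the set
\[
\Sigma=\{\psi\in H_N:\ \|\psi\|=1,\ \|\Pi_K\psi\|\ge3/4\}.
\]
The components of $\A^*y$ are $\langle g_{\alpha i},\J^*y\rangle$, where
\[
g_{\alpha i}=\delta^{2r}\int\chi_{W_\alpha^+}(t)\,\J(t_0,t)^{-1}\phi_i\,dt .
\]
Put $\eps=e^{-M/48}$ and $G_\alpha=\eps^4\,\mathrm{Id}+\sum_{\alpha'\le\alpha}\sum_ig_{\alpha'i}\otimes g_{\alpha'i}$. Call $G_\alpha$ \emph{deficient} if $\langle G_\alpha\psi,\psi\rangle\le2\eps^4$ for some $\psi\in\Sigma$. It suffices to show that $G_{20D}$ is deficient with probability at most $e^{-M}$.

The total length of the windows is smaller than any power of $1/N$. So $\|\J(t_0,t)^{-1}-1\|\le1/4$ on the windows, and $\|G_{20D}\|\le2$.

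Condition on the variables of the first $\alpha-1$ windows. They determine $G_{\alpha-1}$, and also $u^N$ and $\J(t_0,\cdot)$ up to the left end of $W_\alpha$. Suppose that $G_{\alpha-1}$ is deficient, with a vector $\psi$. The function $p(t)=(\J(t_0,t)^{-1})^*\psi$ solves the second equation in \eqref{lift}, and at the left end of $W_\alpha$ it satisfies the hypotheses of Lemma \ref{l_ball}. So there is $i$ such that, with conditional probability at least $1/2$,
\[
|\langle g_{\alpha i},\psi\rangle|=\delta^{2r+2}|f_i|\ge\eps .
\]
In that case
\[
\frac{\det G_\alpha}{\det G_{\alpha-1}}\ge1+\langle G_{\alpha-1}^{-1}g_{\alpha i},g_{\alpha i}\rangle\ge\frac{\langle g_{\alpha i},\psi\rangle^2}{\langle G_{\alpha-1}\psi,\psi\rangle}\ge\eps^{-1}.
\]
Let $\iota_\alpha=1$ if $G_{\alpha-1}$ is not deficient or $\det G_\alpha\ge\eps^{-1}\det G_{\alpha-1}$, and $\iota_\alpha=0$ otherwise. We have shown that $\iota_\alpha=1$ with conditional probability at least $1/2$.

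If $G_{20D}$ is deficient, so are all the $G_\alpha$. Since $\det G_{20D}/\det G_0\le(2\eps^{-4})^D<\eps^{-5D}$, we then have $\sum\iota_\alpha<5D$. By the Azuma--Hoeffding inequality this has probability at most $e^{-5D/2}\le e^{-M}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_main}]
\emph{Step 1: one interval.} In the above setting, let $v'$ satisfy the same tameness condition as $v$, and let $\|v-v'\|\le e^{-M}$. Put $w=\Pi_N(v'-v)$, $\varkappa=e^{-M/3}$ and
\[
\Psi(\zeta)=-\A^*(\A\A^*+\varkappa)^{-1}\J w .
\]
Let $\xi$ denote all the variables in $U_J$. Let $\xi'$ be obtained from $\xi$ by replacing $\zeta$ with $\zeta+\Psi(\zeta)$. It depends measurably on $(v,v',\eta,\xi)$.

Tame pairs form a convex set. On it, by the energy estimate for the linearised equation, the first derivatives of $u^N(t_1)$ in $(v,\zeta)$ are bounded by $C$, and the second ones by $N^C$. Hence
\[
|\Psi|\le C\varkappa^{-1/2}e^{-M}=Ce^{-5M/6},\qquad\|D_\zeta\Psi\|\le N^C\varkappa^{-2}e^{-M}=N^Ce^{-M/3}.
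\]
In particular, all components of $\xi'$ lie in $[-2,2]$. We fix the variables other than $\zeta$ and apply Lemma \ref{l_meas} of the Appendix. This gives
\begin{equation}\label{tv}
\|\D\xi'-\D\xi\|_{var}\le e^{-M/5}.
\end{equation}

The residual of the linearised equation is $\mathfrak r=\J w+\A\Psi=\varkappa(\A\A^*+\varkappa)^{-1}\J w$. Take $y=\varkappa(\A\A^*+\varkappa)^{-1}\mathfrak r$. Then
\[
\|y\|\le\|\mathfrak r\|,\qquad|\A^*y|\le\varkappa^{1/2}\|\mathfrak r\|,\qquad\|\mathfrak r\|^2=\langle w,\J^*y\rangle .
\]
So \eqref{obs} implies $\|\mathfrak r\|\le2e^{-M/8}\|w\|$. Let $u,u'$ be the solutions of \eqref{eq} on $J$ corresponding to $(v,\xi)$ and $(v',\xi')$. By Taylor's formula, Lemma \ref{l_tame} and Proposition \ref{p_obs}, with probability at least $1-e^{-M}$,
\begin{equation}\label{contr}
\|u(t_1)-u'(t_1)\|\le2e^{-9M/8}+N^Ce^{-5M/3}+Ce^{-\sigma N/2}\le e^{-11M/10}.
\end{equation}

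\emph{Step 2: iteration.} Now let $M,\eta,v,v'$ be as in Lemma \ref{l_main}, and put $M_n=(11/10)^nM$. Let $J_0,J_1,\dots$ be consecutive intervals of lengths $\tau(M_n)$, the first starting at $0$. They are dyadic, since their lengths are non-increasing powers of two. Their total length is $t_\infty\le CM^{-1/14}<1$.

Define the windows of $J_n$ with $M_n$ in place of $M$. Let $\xi^n$ be the variables $\xi_{Ii}$ for which $I$ is contained in a window of $J_n$. They all occur in \eqref{U}, because $\delta(M_n)\le\delta(M)$. Fix the remaining variables and absorb them into $\eta$.

Let $u$ be the solution from $v$ corresponding to $(\xi^n)$. We construct variables $\xi'^n$, and the corresponding solution $u'$ from $v'$, by induction. If $\|u-u'\|\le e^{-M_n}$ at the left end of $J_n$, we define $\xi'^n$ by Step 1. Otherwise we put $\xi'^n=\xi^n$. The tameness required in Step 1 follows from Lemma \ref{l_tame}, since the initial data, the original force and $U$ each contribute at most $\nu/16$.

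By \eqref{contr}, outside an event of probability $\sum e^{-M_n}$ the first alternative occurs for every $n$. Then $u(t_\infty)=u'(t_\infty)$ by continuity. After $t_\infty$ the two forces coincide, so $u(1)=u'(1)$.

Finally, consider the sequences $(\xi'^0,\dots,\xi'^n,\xi^{n+1},\xi^{n+2},\dots)$. Condition on $\xi^0,\dots,\xi^{n-1}$ and use \eqref{tv}. We see that passing from $n-1$ to $n$ changes the law of the sequence by at most $e^{-M_n/5}$. Hence the laws of $(\xi'^n)_n$ and $(\xi^n)_n$ differ by at most $\sum e^{-M_n/5}$ on cylinder sets, and so on all Borel sets. Thus $\D u'(1)$ is within this distance of $\D S(v',\eta+U)$. Adding the two errors and averaging over the fixed variables proves the lemma.
\end{proof}

\section{Applications}

\subsection{Admissible random forces}\label{s_noise}

\emph{Haar series.} Let $\{\psi_m\}$ be a trigonometric orthonormal basis of $H$ containing the $\phi_i$. Let $h_I$ equal $1$ on the left half of $I$, $-1$ on its right half, and $0$ elsewhere. Take the $\eta_j$ to be independent copies of
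\[
\sum_mb_m\Big(\xi^m_*+\sum_{j\ge0}a_j\sum_{|I|=2^{-j}}\xi^m_Ih_I(t)\Big)\psi_m .
\]
Here the variables $\xi$ are i.i.d., with a Lipschitz density supported in $[-1,1]$ and positive at $0$. We assume that
\[
\sum|b_m||\psi_m|_\sigma<\infty,\qquad b_m\ne0\ \text{ if }\psi_m\in H_0,\qquad\sum a_j<\infty,\qquad a_j\ge c\,2^{-q_0j}.
\]
The series converges uniformly in $t$ and $\xi$. This gives (H1). It also gives (H2), because the force is small once finitely many of the $\xi$ are small.

For (H3) take $\chi=1_{[0,1)}$. If $|I|=2^{-j}$, then $1_I=|I|+\sum_{I'\supsetneq I}\pm(|I|/|I'|)h_{I'}$ on $[0,1)$. So adding $s1_I\phi_i$ shifts $j+1$ of the variables, each by at most $C|s|2^{q_0j}$. Hence (H3) holds with $a=1$ and $q=q_0+1$.

\smallskip
\emph{Forces with memory.} Let $\eta^0$ be any process satisfying (H1) and (H2). On each unit interval add to it an independent copy of $\eps\sum_{I,i}|I|^{q}\xi_{Ii}\chi_I\phi_i$, where $\eps,q>0$ and the $\xi$ are as above. With the filtration generated by both summands, the sum satisfies (H1) and (H2). It satisfies (H3) because, given $\eta^0$, a bump shifts a single variable. The added term may be arbitrarily small. If $\chi$ is smooth and $q$ is large, it has any prescribed number of time derivatives. No stationarity or decay of correlations is required of $\eta^0$.

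\subsection{The 2D and 3D Navier--Stokes systems}

Let $d=2$ or $3$. Let $H$ be the space of divergence-free fields with zero mean, and $B(u,v)=\Pi(u\cdot\nabla v)$. Then \eqref{Bk} holds. A \emph{Leray solution} on $[0,1]$ is a weak solution $u\in L^2(0,1;H^1)$, weakly continuous in $H$, such that
\begin{equation}\label{en}
\|u(t)\|^2+2\nu\int_s^t\|\nabla u\|^2\le\|u(s)\|^2+2\int_s^t\langle\eta,u\rangle
\end{equation}
for $s=0$ and almost all $s>0$, and for all $t\ge s$. We use two classical facts; see \cite[Chapter III]{Te} and \cite{RRS}.

-- Every subsequence of the Galerkin approximations has a further subsequence converging to a Leray solution, weakly in $H$ at each time.

-- If there is a strong solution, that is, one in $L^\infty H^1\cap L^2H^2$, then every weak solution with the same data which satisfies \eqref{en} from the initial time coincides with it.

A \emph{selection} is a Borel map $S$ such that $S(v,\eta)=u(1)$ for some Leray solution $u$ with $u(0)=v$ and force $\eta$. For $d=2$ there is exactly one. For $d=3$ selections exist. Indeed, the cluster points of $u^N(1)$ in $H^{-1}$ form a non-empty compact set depending measurably on $(v,\eta)$, and the Kuratowski--Ryll-Nardzewski theorem applies.

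\begin{thm}\label{t_NS}
Let $d=2$ or $3$ and $\nu>0$, and let $\eta$ satisfy (H1)--(H3). Then Theorems \ref{t_main} and \ref{t_final} hold for the Navier--Stokes system, for arbitrary selections $S_j$. The numbers $\eps_n$, $C$ and $\kappa$ do not depend on the selections.
\end{thm}

\begin{proof}
\emph{Step 1: splitting.} With $m=k+l$, the vector $Q(ae^{ik\cdot x},be^{il\cdot x})$ equals $ie^{im\cdot x}$ times the projection of $(a\cdot l)b+(b\cdot k)a$ onto the orthogonal complement of $m$. Let $k,l$ be non-parallel, and let $\perp$ denote rotation by a right angle in their plane. For $a=k^\perp/|k|$ and $b=l^\perp/|l|$ the projection is
\[
\pm\frac{|k\times l|\,(|l|^2-|k|^2)}{|k||l||m|}\,\frac{m^\perp}{|m|}.
\]
If $d=3$, take also for $a$ a unit normal to the plane, with the same $b$. The projection is then $\pm|k\times l||l|^{-1}a$. For lattice vectors with $|k|\ne|l|$, both $|k\times l|$ and $\big||l|^2-|k|^2\big|$ are at least $1$. This proves (A1).

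\emph{Step 2: dissipativity.} Put $A_0=\int_0^1\|\eta\|\,dt\le C[\eta]$. By \eqref{en} and the Gronwall lemma for square roots, the left-hand side of \eqref{en} is at most $(\|u(s)\|+A_0)^2$. So $\|u(s)\|\ge\|u(1)\|-A_0$ for almost all $s$. Taking now $s=0$, $t=1$ and using $\|\nabla u\|\ge\|u\|$, we get
\[
(1+2\nu)(\|u(1)\|-A_0)_+^2\le(\|v\|+A_0)^2 .
\]
This gives (A2) with $\gamma=(1+2\nu)^{-1/2}$.

\emph{Step 3: regularity near zero.} The solution of Lemma \ref{l_tame} is strong, which gives the first part of (A3). Now let $\eps=\|v\|+[\eta]$ be small. By Step 2, $\int_0^1\|\nabla u\|^2\le C\eps^2$. So there is $t_0\in(0,1/2)$ such that \eqref{en} holds from $t_0$ and $\|\nabla u(t_0)\|\le C\eps$. Since $\sum|k|^{-4}<\infty$, we have $|u(t_0)|_0\le C\eps$.

Apply \eqref{yY} to the Galerkin solutions starting from $\Pi_Nu(t_0)$, with $s(t)=\min(\sigma,\nu(t-t_0)/4)$. Since $\|\nabla u^N\|_{L^\infty}\le Y$ and $\int Y$ is bounded, the usual $H^1$ estimate shows that their limit is a strong solution. It therefore equals $u$ on $[t_0,1]$. As $s(1)=\sigma$, we obtain $|u(1)|_\sigma\le C\eps$.
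\end{proof}

\begin{rem}
The bounds are uniform in the selections. By conditioning, Theorem \ref{t_main} therefore remains true if the selections are random and independent of the force and the initial data.
\end{rem}

Call a process $u$ an \emph{adapted Leray solution} if it is a Leray solution on each $[j-1,j]$ and $u(j)$ is $\F_j$-measurable. No Markov property is required.

\begin{coro}\label{c_all}
Let $d=3$ and assume (H1)--(H3). Suppose that a.s.\ the solution $u^0$ with $u^0(0)=0$ is strong for all times. Then every adapted Leray solution with $\|u(0)\|\le R_0$ satisfies
\[
\|\D u(n)-\D u^0(n)\|_{var}\le\eps_n\to0 .
\]
In particular, for a stationary force all these solutions converge to the same measure $\mu$.
\end{coro}

\begin{proof}
Steps 2 and 3 above apply to all Leray solutions. So, in the notation of the proof of Theorem \ref{t_main}, on the event $w_jb_j>0$ the pair $u(j),u^0(j)$ satisfies \eqref{vv}, and both solutions are tame on $[j,j+1]$.

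Let $\Gamma\subset H$ be Borel. Let $\Theta_j(v,\zeta)$ be the indicator of the following Borel set: the strong solution with data $(v,\zeta)$ exists up to time $n-j-1$ and ends in $\Gamma$. By weak--strong uniqueness,
\[
1_\Gamma(u(n))\ge\Theta_j(u(j+1),\eta(j+1+\cdot)),
\]
with equality for $u^0$. Now \eqref{part} and Lemma \ref{l_loc} give
\[
\PP(u(n)\in\Gamma)\ge\PP(u^0(n)\in\Gamma)-\omega(M)/c_0-\E\pi_n .
\]
Since $\Gamma$ is arbitrary, the estimate follows. The last assertion follows from Theorem \ref{t_final}(i) applied to $u^0$.
\end{proof}

\subsection{Appendix}

Let $\xi\in[-1,1]^n$, $n\ge2$, have i.i.d.\ components distributed as in \eqref{U}. Denote its density by $\varpi$. Then $\|\nabla\varpi\|_{L^1}\le Cn$.

\begin{lem}\label{l_meas}
If $\Psi:[-1,1]^n\to\R^n$ is $C^1$ and $|\Psi|+\|D\Psi\|\le\theta\le1/(4n)$, then $\|\D(\xi+\Psi(\xi))-\D\xi\|_{var}\le Cn\theta$.
\end{lem}

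\begin{proof}
For $0\le s\le1$ the map $\Psi_s=\mathrm{id}+s\Psi$ is injective on the cube, and its Jacobian differs from $1$ by at most $2n\theta\le1/2$. Hence
\[
\int|\varpi\circ\Psi_1-\varpi|\le\theta\int_0^1\!\!\int|\nabla\varpi|\circ\Psi_s\,dx\,ds\le Cn\theta,
\]
the integrals in $x$ being taken over the cube. So for every Borel set $\Gamma$,
\[
\PP(\Psi_1(\xi)\in\Gamma)\le\int1_\Gamma(\Psi_1)\,\varpi(\Psi_1)\det D\Psi_1+Cn\theta\le\PP(\xi\in\Gamma)+Cn\theta .\qedhere
\]
\end{proof}

\begin{lem}\label{l_cartan}
Let $f$ be holomorphic with $|f|\le1$ in the polydisc of radius $40$ in $\mathbb C^n$. Suppose that $|f|\ge e^{-L}$, $L\ge1$, at some point of the closed unit polydisc. Then $\PP(|f(\xi)|\ge e^{-CL\log n})\ge1/2$.
\end{lem}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11, Theorem 4]{Le} in the following form. Let $g$ be holomorphic with $|g|\le1$ in $\{|t|<12\}$, and let $\max_{|t|\le1}|g|\ge e^{-L}$. Then for $0<\beta\le1/2$ the set $\{t\in[0,1]:|g(t)|<\beta^{CL}\}$ has measure at most $\beta$.

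Let the given point be $x+iy$. Applying the estimate to $g(t)=f(x+ty)$, we find a real point $x^*\in[-2,2]^n$ with $|f(x^*)|\ge e^{-CL}$.

Put $\xi_s=\xi+s(x^*-\xi)$ and $s_0=cn^{-2}$. If $c$ is small, Lemma \ref{l_meas} gives $\|\D\xi_s-\D\xi\|_{var}\le1/4$ for $0\le s\le s_0$. For each fixed $\xi$ apply Cartan's estimate to $s\mapsto f(\xi_s)$, with $\beta=s_0/4$. It shows that $|f(\xi_s)|<e^{-CL\log n}$ on at most a quarter of $[0,s_0]$. By Fubini's theorem,
\[
\PP\big(|f(\xi)|<e^{-CL\log n}\big)\le\frac14+\frac1{s_0}\int_0^{s_0}\PP\big(|f(\xi_s)|<e^{-CL\log n}\big)\,ds\le\frac12 .\qedhere
\]
\end{proof}

\end{document}
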